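\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{times,amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\Pj}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aff}{Aff}

\begin{document}
\title[Smooth foliations on compact K\"ahler manifolds]{Transversely projective structures on smooth foliations on compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
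We prove that a smooth codimension one foliation on a compact K\"ahler manifold of any dimension either has a regular transversely projective structure or is defined, on a finite \'etale covering, by a closed meromorphic $1$-form. This determines exactly which of these foliations have no regular transversely projective structure. In particular, quasi-smooth fibrations have good orbifold base, as conjectured by Fazoli, Melo and Pereira, and on a simply connected manifold the foliation is a smooth fibration over the projective line.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{FMP}, Fazoli, Melo and Pereira, prompted by examples of Biswas and Dumitrescu \cite{BD}, determined the smooth foliations on compact complex surfaces that carry no (regular) transversely projective structure. Their proof runs through Brunella's classification \cite{Bru}, which has no known counterpart in higher dimension. Beyond surfaces they treated fibrations on projective threefolds, and they conjectured that their result on fibrations holds for all compact K\"ahler manifolds.

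This article solves the problem for all smooth codimension one foliations on compact K\"ahler manifolds. The main result, Theorem \ref{T:main}, says that \emph{such a foliation fails to be transversely projective exactly when it is not a fibration and is defined, on a finite \'etale covering, by a closed meromorphic $1$-form which is of neither of the following two types: without residues and with only double poles, or logarithmic with all residues equal up to sign.}

The case of fibrations, Theorem \ref{T:fibration}, is the conjecture of \cite{FMP}. Another consequence, Corollary \ref{C:simply}, is that on a simply connected compact K\"ahler manifold every smooth codimension one foliation is given by a submersion onto $\Pj^1$. In codimension one, this proves Touzet's conjecture that smooth foliations on rationally connected manifolds are algebraically integrable \cite[Conjecture 1.1]{Dru}. The version stated in \cite{Fig} also asks that the leaves be rationally connected; we do not address that point.

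Several special cases were known. Ghys \cite{Ghy} classified the foliations on homogeneous manifolds. Touzet described those with trivial canonical class \cite{Tou08}, with pseudo-effective conormal bundle \cite{Tou13}, and with an invariant transverse measure \cite{Tou15}. Touzet's conjecture was proved by Druel for weak Fano manifolds \cite{Dru}, and by Figueredo in codimension one on threefolds with nef anticanonical bundle \cite{Fig}. For projective manifolds, Theorem \ref{T:fibration} can also be deduced, by a base change, from Pieloch's theorem that a morphism to $\Pj^1$ with at most one singular fiber has a section \cite{Pie}. His proof is symplectic, as is ours.

We use no classification of the ambient manifolds. The new case is that of a normal bundle of positive degree. The obstructions to a projective structure then lie in the first cohomology of its negative powers. In Section \ref{S:prelim} we use Reider's method to kill them by allowing poles, and a Bogomolov type inequality to force flatness when the poles are few. Sections \ref{S:fibrations} and \ref{S:closed} treat fibrations and closed forms. Sections \ref{S:negative}, \ref{S:few} and \ref{S:reference} treat the three possible behaviors of the normal bundle, and Section \ref{S:synthesis} concludes.

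\section{Transversely projective foliations}\label{S:prelim}

\subsection{Foliations}
Throughout, $(X,\kappa)$ is a connected compact K\"ahler manifold of dimension $n\ge2$, and $\F$ is a smooth holomorphic foliation of codimension one on $X$. It is given by submersions $z_i:U_i\to\C$ with $z_i=\phi_{ij}(z_j)$ locally on overlaps. Its normal bundle $N$ fits in the sequence
\begin{equation}\label{E:conormal}
0\to N^{-1}\to\Omega^1_X\to\Omega^1_\F\to0,
\end{equation}
where $N^{-1}$ is generated by the $dz_i$. We write $\omega\in H^0(X,\Omega^1_X\otimes N)$ for the corresponding nowhere vanishing form. An irreducible invariant hypersurface $Y$ is a compact leaf, and $\cO_X(Y)|_Y\simeq N|_Y$ is flat.

A \emph{fibration} is a holomorphic map with connected fibers onto a compact Riemann surface. We say that $\F$ is a fibration if its leaves are the supports of the fibers of such a map. This holds if $\F$ has a non-constant meromorphic first integral, since the latter is locally a function of $z_i$. We say that $\F$ is \emph{virtually closed} if its pull-back to some finite \'etale covering is defined by a closed meromorphic $1$-form. It is \emph{transversely projective} if it can be defined by local submersions to $\Pj^1$ which differ on overlaps by M\"obius transformations.

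\subsection{Intersection numbers}
For $\alpha,\alpha'\in H^{1,1}(X,\R)$ put $\alpha\cdot\alpha'=\int_X\alpha\wedge\alpha'\wedge\kappa^{n-2}$ and $\deg\alpha=\alpha\cdot\kappa$. Line bundles and divisors stand for their classes, and $\equiv$ denotes equality of classes. Distinct prime divisors have non-negative product, which vanishes only if they are disjoint. By the Hodge index theorem the form has signature $(1,h^{1,1}-1)$. Hence
\[
\cC=\{\alpha:\alpha^2\ge0,\ \deg\alpha\ge0\}
\]
is a convex cone whose non-zero elements have positive degree. The product of two non-zero elements of $\cC$ is positive, unless they are proportional and of square zero.

\begin{thm}[Totaro \cite{Tot}, Pereira \cite{Per}]\label{T:three}
Given three pairwise disjoint connected effective divisors on $X$ with proportional classes, there is a fibration which maps each of them to a point.
\end{thm}

Compact leaves are disjoint and of square zero, so their classes are proportional. It follows that $\F$ is a fibration if it has infinitely many compact leaves.

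\subsection{Affine and projective connections}
Let $S(\phi)=(\phi''/\phi')'-\frac12(\phi''/\phi')^2$ be the Schwarzian derivative. The cocycles $\beta_{ij}=(\phi_{ij}''/\phi_{ij}')\,dz_j$ and $s_{ij}=S(\phi_{ij})\,dz_j^2$ define classes
\[
\beta\in H^1(X,N^{-1}),\qquad s\in H^1(X,N^{-2}).
\]
The image of $\beta$ in $H^1(X,\Omega^1_X)$ is $c_1(N)$, up to a non-zero factor. This gives Bott's relation $N\cdot N=0$, and shows that $\beta\neq0$ when $\deg N\ne0$.

An effective divisor $D$ \emph{kills} a class in $H^1(X,L)$ if the image of the class in $H^1(X,L(D))$ is zero. An \emph{affine connection} $h$, respectively a \emph{projective connection} $q$, with poles bounded by $D$ is a collection of sections of $\cO_X(D)$ over the $U_i$ such that
\[
h_jdz_j-h_idz_i=\beta_{ij},\qquad\text{respectively}\qquad q_jdz_j^2-q_idz_i^2=s_{ij}.
\]
It exists if and only if $D$ kills $\beta$, respectively $s$. The derivatives along the leaves glue to meromorphic sections $d_\F h$ of $\Omega^1_\F\otimes N^{-1}$ and $d_\F q$ of $\Omega^1_\F\otimes N^{-2}$. A connection is \emph{flat} if this section vanishes; its poles are then compact leaves. Solving $S(u_i)=q_i(z_i)$, one sees that $\F$ is transversely projective if and only if it has a flat projective connection without poles.

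A direct computation gives
\begin{equation}\label{E:riccati}
(dh_j-\tfrac12h_j^2dz_j)\otimes dz_j-(dh_i-\tfrac12h_i^2dz_i)\otimes dz_i=s_{ij}.
\end{equation}
An affine connection with poles bounded by $D_1$ defines meromorphic connections on the bundles $N^{-k}$, namely $\nabla(g\,dz_i^k)=(dg-kh_ig\,dz_i)\otimes dz_i^k$. Since $S(\phi_{ij})$ is a function of $z_j$, the cocycle $\nabla s_{ij}$ defines a class
\[
\nabla s\in H^1(X,N^{-3}(D_1)).
\]

\begin{lemma}\label{L:lift}
Let $h$ and $q$ have poles bounded by $D_1$ and $D_2$, and let $D_3$ kill $\nabla s$. Put
\[
\Pi=\max\bigl(D_2+(D_2)_\red,\ D_1+D_2,\ D_1+D_3\bigr).
\]
If $H^0(X,\Omega^1_X\otimes N^{-2}(\Pi))=0$, then $q$ is flat.
\end{lemma}
\begin{proof}
Write $\nabla s_{ij}=r_jdz_j^3-r_idz_i^3$, where the $r_i$ have poles bounded by $D_1+D_3$. The forms $(dq_i-(2h_iq_i+r_i)dz_i)\otimes dz_i^2$ glue to a section of $\Omega^1_X\otimes N^{-2}(\Pi)$ which lifts $d_\F q$.
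\end{proof}

\subsection{Twisted $1$-forms}
Let $\widetilde X$ be the universal covering of $X$. A \emph{development} is a non-constant holomorphic map $u$ from $\widetilde X$ to $\Pj^1$, $\C$ or $\D$, equivariant for a representation of $\pi_1(X)$, its monodromy, by isometries of the metric of constant curvature. The pull-backs of the tangent bundle and of the area form descend to a line bundle $M_u$ and a semipositive form $\Theta_u$ on $X$, and $du\in H^0(X,\Omega^1_X\otimes M_u)$. The class of $\Theta_u$ is a positive multiple of $M_u$ for the target $\Pj^1$, and a negative multiple for the target $\D$. For the targets $\C$ and $\D$, \emph{the monodromy has no fixed point}: if it fixed $0$, then $|u|$ would descend to $X$ and violate the maximum principle.

The next lemma is a form of the Bogomolov--Castelnuovo--de Franchis inequality. The identity \eqref{E:demailly} is Demailly's \cite{Dem}. For the case of equality compare \cite{Sim,Tou13}.

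\begin{lemma}\label{L:bogomolov}
Let $L$ be a line bundle and $0\ne\theta\in H^0(X,\Omega^1_X\otimes L^{-1})$. Suppose that $L\equiv A+\Gamma$, where $\deg A>0$ and $\Gamma$ is an effective $\R$-divisor. Then $A^2\le0$. If $\Gamma=0$ and $A^2=0$, then $L^{-1}=M_u$ and $\theta=du$ for a development $u$ to $\D$.
\end{lemma}
\begin{proof}
For a metric $e^{-\varphi}$ on $L$, with curvature $\Theta=i\partial\bar\partial\varphi$, put $\tau=ie^\varphi\theta\wedge\bar\theta$ and $\partial_\varphi\theta=d\theta+\partial\varphi\wedge\theta$. Then $i\partial\bar\partial\tau=\Theta\wedge\tau+e^\varphi\partial_\varphi\theta\wedge\overline{\partial_\varphi\theta}$. So, for every metric of class $C^2$,
\begin{equation}\label{E:demailly}
\int_X\Theta\wedge\tau\wedge\kappa^{n-2}=-\int_Xe^\varphi\,\partial_\varphi\theta\wedge\overline{\partial_\varphi\theta}\wedge\kappa^{n-2}\le0.
\end{equation}

Write $\Gamma=\sum a_jC_j$. Give $\cO_X(C_j)$ a smooth metric with curvature $\Theta_j$, and let $\sigma_j$ be its canonical section. Choose $\varphi_0$, with associated forms $\Theta_0$ and $\tau_0$, so that $\alpha_0=\Theta_0-\sum a_j\Theta_j$ is harmonic. Its trace $\Lambda\alpha_0$ is a constant $c>0$. The function $w=\prod|\sigma_j|^{2a_j}\Lambda\tau_0\ge0$ is H\"older continuous, with mean $\bar w>0$. The equation
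\[
\Lambda i\partial\bar\partial\psi+c=we^\psi
\]
has a $C^2$ solution, smooth if $\Gamma=0$, by the method of Kazdan and Warner \cite{KW}. Indeed, very negative constants are subsolutions. If $\Lambda i\partial\bar\partial v=w-\bar w$, then $av+b$ is a supersolution as soon as $a\bar w\ge c$ and $e^{av+b}\ge a$.

Put $\alpha=\alpha_0+i\partial\bar\partial\psi$ and $\tau=e^\psi\prod|\sigma_j|^{2a_j}\tau_0$. The weight $\varphi_0+\psi+\sum a_j\log(|\sigma_j|^2+\varepsilon)$ has curvature at least $\alpha+\sum a_j\frac{\varepsilon}{|\sigma_j|^2+\varepsilon}\Theta_j$. Apply \eqref{E:demailly} to it and let $\varepsilon\to0$. Dominated convergence gives $\int\alpha\wedge\tau\wedge\kappa^{n-2}\le0$. The form $\alpha-\tau$ is primitive and $\tau\wedge\tau=0$, so both terms on the right of
\[
4\pi^2A^2=\int_X(\alpha-\tau)^2\wedge\kappa^{n-2}+2\int_X\alpha\wedge\tau\wedge\kappa^{n-2}
\]
are non-positive.

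If $\Gamma=0$ and $A^2=0$, then $\varphi=\varphi_0+\psi$ satisfies $\partial\bar\partial\varphi=e^\varphi\theta\wedge\bar\theta$ and $\partial_\varphi\theta=0$. For $\theta_0=e^{\varphi/2}\theta/\sqrt2$ and $\theta_1=\frac12(\partial\varphi-\bar\partial\varphi)$, this reads $d\theta_0=-\theta_1\wedge\theta_0$ and $d\theta_1=-2\theta_0\wedge\bar\theta_0$. These are the Maurer--Cartan equations of $\mathrm{Aut}(\D)$, viewed as the unit tangent bundle of $\D$. Integrating them gives $u$.
\end{proof}

The following consequence is essentially due to Touzet \cite{Tou13}.

\begin{prop}\label{P:nonpositive}
If $\deg N\le0$, then $\F$ is transversely projective. In general, $\F$ is transversely projective as soon as its pull-back to a finite \'etale covering is.
\end{prop}
\begin{proof}
If $\deg N<0$, Lemma \ref{L:bogomolov} with $L=N^{-1}$ gives $\omega=du$. Thus $u$ is a submersion and defines the structure. If $\deg N=0$, then $N\equiv0$, so $N$ is unitary flat. By \eqref{E:demailly}, $\omega$ is closed in flat frames, and its primitives define the structure. If $\deg N>0$, then $N^{-2}$ has no sections on any finite \'etale covering. A holomorphic projective connection on a Galois covering is therefore unique, and it descends.
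\end{proof}

\subsection{Killing cohomology classes}
The next lemma is Reider's method \cite{Rei}; see also \cite{Sak}.

\begin{lemma}\label{L:reider}
Let $M$ be a line bundle with class in $\cC\setminus\{0\}$, and let $0\to M^{-1}\to E\to\cO_X\to0$ be the extension given by a non-zero class $\gamma\in H^1(X,M^{-1})$. One of the following holds.
\begin{enumerate}
\item[(a)] $M\cdot M=0$, and $M=M_u$ for a development $u$ to $\Pj^1$ whose monodromy has no fixed point.
\item[(b)] $E$ has a saturated invertible subsheaf of degree at least $-\frac12\deg M$.
\end{enumerate}
Any subsheaf as in (b) maps isomorphically onto $\cO_X(-D)\subset\cO_X$ for an effective divisor $D\ne0$. This divisor kills $\gamma$, and
\[
M-2D\in\cC,\qquad (D-M)\cdot C\ge0\quad\text{for every component $C$ of $D$}.
\]
If all the numbers $(D-M)\cdot C$ vanish, then $M(-D)$ is trivial on the scheme $D$, and there is an exact sequence
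\begin{equation}\label{E:destab}
0\to\cO_X(-D)\to E\to M^{-1}(D)\to0
\end{equation}
which splits over $X\setminus D$.
\end{lemma}
\begin{proof}
If (b) fails, $E$ is stable, hence Hermite--Einstein \cite{UY}. The Bogomolov--L\"ubke inequality \cite[Chapter IV]{Kob} says that $\int(4c_2(E)-c_1(E)^2)\kappa^{n-2}\ge0$, with equality only if the metric is projectively flat. The integral equals $-M\cdot M\le0$. So the bundle of lines in $E$ is flat with unitary monodromy, which has no fixed point by stability. The section given by $M^{-1}\subset E$ has normal bundle $M$ and yields $u$.

A subsheaf as in (b) is not contained in $M^{-1}$, by degree. So it maps onto some $\cO_X(-D)$. Then $D$ kills $\gamma$, and hence $D\neq 0$. The corresponding section $\sigma$ of $E(D)$ has no zeros in codimension one, and none outside $D$. On the scheme $D$ it is a section of $M^{-1}(D)$ which vanishes identically on no component. Hence $(D-M)\cdot C\ge0$, and $(M-2D)^2=M\cdot M+4D\cdot(D-M)\ge0$. If the numbers $(D-M)\cdot C$ vanish, then $\sigma$ has no zeros. This gives the triviality and \eqref{E:destab}, which is split by $M^{-1}$ outside $D$.
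\end{proof}

We call such a $D$ a \emph{Reider divisor} of $\gamma$. The Reider divisor of the zero class is $0$ by convention.

\section{Fibrations}\label{S:fibrations}

\subsection{Orbifold base}
Let $f:X\to B$ be a fibration, and let $m_b$ be the greatest common divisor of the coefficients of $f^*b$. The orbifold base of $f$ is $(B,\Delta)$, where $\Delta=\sum(1-1/m_b)\,b$. It is \emph{bad} if $B=\Pj^1$ and, in a suitable coordinate, $\Delta$ is supported on $\{0,\infty\}$ with $m_0\ne m_\infty$. Otherwise it is \emph{good}, that is, uniformizable. The fibration is \emph{quasi-smooth} if all its fibers have smooth support. The foliation defined by a quasi-smooth fibration is transversely projective if and only if the orbifold base is good \cite[Theorem 3.1 and Proposition 3.2]{FMP}.

\begin{thm}\label{T:fibration}
A quasi-smooth fibration on a compact K\"ahler manifold has good orbifold base. Hence $\F$ is transversely projective whenever it is a fibration.
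\end{thm}

We use two facts from symplectic topology. First, let a proper submersion carry a closed $2$-form which is symplectic on the fibers. The orthogonal complements of the fibers form a connection. Its parallel transports are symplectomorphisms, and they are Hamiltonian along contractible loops \cite[Chapter 6]{MS}. Second, every Hamiltonian diffeomorphism of a closed symplectic manifold has a fixed point. This is contained in the homological Arnold conjecture over $\Q$, proved by Fukaya and Ono \cite{FO} and by Liu and Tian \cite{LT}.

\subsection{Proof of Theorem \ref{T:fibration}}
Let $f:X\to\Pj^1$ be quasi-smooth and submersive over $\C^*$. Put $a=m_0$ and $b=m_\infty$. By symmetry, it suffices to show that $b$ divides $a$.

Extracting the roots $t=f^{1/a}$ and $w=f^{-1/b}$ and normalizing, we get cyclic \'etale coverings $V_0$ of $f^{-1}(\C)$ and $V_\infty$ of $f^{-1}(\Pj^1\setminus\{0\})$. The maps $t:V_0\to\C$ and $w:V_\infty\to\C$ are proper submersions. We give them the connections defined by $\kappa$, and identify their fibers over $1$ with $F=f^{-1}(1)$. Let $g$ be the deck transformation of $V_\infty$ with $w\circ g=\zeta w$, where $\zeta=e^{2\pi i/b}$.

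Let $\Phi:F\to F$ be the parallel transport for $f$ along $a$ turns of the unit circle. In $V_0$ this is the transport along a loop, so $\Phi$ is Hamiltonian. In $V_\infty$ we have $\Phi=g^aP$, where $P$ is the transport along a path from $1$ to $\zeta^{-a}$.

Let $R$ be the transport in $V_\infty$ along the segment from $1$ to $0$. Since $g$ preserves the connection, the transport along the broken line from $1$ to $0$ to $\zeta^{-a}$ is $g^{-a}R^{-1}g^aR$. The two paths are homotopic, so $P=g^{-a}R^{-1}g^aR\,\Psi$ with $\Psi$ Hamiltonian. Therefore $R^{-1}g^aR=\Phi\Psi^{-1}$ is Hamiltonian and has a fixed point. A deck transformation with a fixed point is trivial. So $g^a=\mathrm{id}$, and $b$ divides $a$. \qed

\section{Foliations defined by closed $1$-forms}\label{S:closed}

\subsection{Transversely projective structures}
We single out two types of closed meromorphic $1$-forms $\eta$.
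\begin{enumerate}
\item[(A)] $\eta$ has no residues, and all its poles (if any) have order two.
\item[(M)] $\eta$ has simple poles, and all its residues are $\pm\lambda$ for some $\lambda\in\C^*$.
\end{enumerate}
For turbulent foliations on surfaces, the following criterion is \cite[Theorem 4.4]{FMP}.

\begin{prop}\label{P:criterion}
Suppose that $\F$ is not a fibration and is defined by a closed meromorphic $1$-form $\eta$. Then $\eta$ has no zeros, and $\F$ is transversely projective if and only if $\eta$ is of type (A) or (M).
\end{prop}
\begin{proof}
Locally $\eta=g(z_i)dz_i$, so a component of its zero set is a compact leaf. Near this leaf $\eta$ would have a primitive vanishing on it. This would give infinitely many compact leaves, which is excluded.

Let $v$ denote local primitives of $\eta$. The maps $v$ in type (A), and $e^{v/\lambda}$ in type (M), are submersions to $\Pj^1$ and define a projective structure.

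Conversely, let $q$ be a flat holomorphic projective connection. The Schwarzians $S(v)$ form a flat meromorphic one. So $(S(v)-q_i)dz_i^2=k\eta^2$, where $k$ is a meromorphic first integral, hence a constant. If $k=0$, then $q_i=S(v)$. If $k=1/(2\lambda^2)$, then $q_i=S(e^{v/\lambda})$. Thus near every point of $X$ there is a submersion $u$ to $\Pj^1$ with $\eta=du$ in the first case, and $\eta=\lambda\,du/u$ in the second.
\end{proof}

\subsection{Rank one local systems}
We recall two known results. The first is Deligne's.

\begin{lemma}\label{L:deligne}
Let $f:X\to B$ be a fibration, smooth over a Zariski open set $B^\circ$. Every rank one local subsystem of $R^1f_*\C|_{B^\circ}$ has finite monodromy.
\end{lemma}
\begin{proof}
The local system is semisimple, and its irreducible summands underlie polarized complex variations of Hodge structure \cite[1.12--1.13]{Del}. So its rank one subsystems are unitary. As $R^1f_*\C$ is defined over $\Z$, the values of the character are algebraic integers all of whose conjugates have modulus one. They are roots of unity by Kronecker's theorem.
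\end{proof}

The second is due to Beauville, Simpson and Campana. We use it in the form proved in \cite{Dlz}, combined with the fact that a hyperbolic orbifold is finitely covered by a curve of genus at least two.

\begin{thm}\label{T:GL}
Let $\rho:\pi_1(X)\to\Aff(\C)$ have no fixed point in $\C$, and let its linear part $\chi$ have infinite image. Then a finite \'etale covering of $X$ has a fibration onto a curve $C$ of genus at least two such that the restriction of $\chi$ to this covering factors through $\pi_1(C)$.
\end{thm}

\subsection{Affine connections with one simple pole}

\begin{prop}\label{P:log}
Let $Y$ be a compact leaf which kills $\beta$, with $N\equiv\ell Y$ and $\ell\ge2$. Suppose that every character of $\pi_1(X)$ which is trivial on $\pi_1(Y)$ is trivial. Then $\F$ is transversely projective or virtually closed.
\end{prop}
\begin{proof}
Let $h$ be an affine connection with poles bounded by $Y$. The residues of the forms $h_idz_i$ glue to a constant $\lambda$ on $Y$. Hence $dh_i\wedge dz_i$ is a global holomorphic $2$-form. Comparing $\nabla$ with a Chern connection gives $c_1(N)+\lambda[Y]=\frac{i}{2\pi}[dh_i\wedge dz_i]$. The two sides have different Hodge types, so both vanish. Thus $h$ is flat and $\lambda=-\ell\in\Q$.

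The non-constant solutions of $u''=h_iu'$ are submersions defining $\F$ on $X\setminus Y$. Their continuation has a monodromy $\rho:\pi_1(X\setminus Y)\to\Aff(\C)$, with linear part $\chi$. Near $Y=\{z=0\}$,
\[
u=z^{1-\ell}g(z)+c\log z+c',\qquad g(0)\ne0,
\]
where $c=0$ if $\ell\notin\Z$. If $\ell\in\Z$, then $\chi$ is a character of $\pi_1(X)$. Let $G$ be the fundamental group of a punctured tubular neighborhood of $Y$. The meridian is central in $G$.

If $\rho$ fixes a point of $\C$, say $0$, then $c=0$, and $du/u$ is a closed meromorphic form on $X$ defining $\F$.

Suppose that $\chi$ has finite image. If $\ell\in\Z$, then $du$ is a meromorphic form on a finite \'etale covering. If $\ell\notin\Z$, then $\rho(G)$ commutes with a non-trivial rotation about $c'$, so it is a finite group of rotations. A negative power of $u-c'$ is then a holomorphic first integral near $Y$. Hence $\F$ has infinitely many compact leaves, and Theorem \ref{T:fibration} applies.

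Assume from now on that $\rho$ has no fixed point and that $\chi$ has infinite image. If $c\neq0$, then $\rho(G)$ commutes with a non-trivial translation. So $\chi$ is trivial on $\pi_1(Y)$, hence trivial, which is absurd. Therefore $c=0$. If $\ell=2$, the maps $u$ extend to submersions to $\Pj^1$, and $\F$ is transversely projective. It remains to rule out $\ell>2$.

The image of the meridian has finite order $l$. By Selberg's lemma, the image of $\rho$ has a torsion free normal subgroup of finite index. It defines a finite covering $X'\to X$, \'etale outside $Y$ and with ramification index $l$ along the reduced preimage $Y'$ of $Y$. Since $Y$ is smooth, $X'$ is a compact K\"ahler manifold. The pulled back foliation is smooth, with local first integral $z^{1/l}$ along $Y'$. Now $\rho$ is defined on $\pi_1(X')$, and $u$ has poles of order $k=l(\ell-1)\ge2$ along $Y'$. So the new normal bundle is $N'\equiv(k+1)Y'$. There is still no fixed point, because the barycenter of a finite orbit is fixed. By Theorem \ref{T:GL}, after a further \'etale covering, there is a fibration $p:X'\to C$ onto a curve of genus at least two through which $\chi$ factors.

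The general fiber $F$ of $p$ is everywhere transverse to the foliation. Otherwise some irreducible component $T$ of the tangency locus dominates $C$. Along $T$, the ratio of $dp$ to the form defining the foliation is a non-zero holomorphic section of $p^*T_C\otimes N'^{-1}$. But $p^*T_C$ has negative degree on $T$. Also $Y'$ has non-negative degree on $T$, being effective and numerically trivial on itself. This is a contradiction.

The form $du|_F$ is single-valued and has no residues. Its periods give a flat multivalued section of $R^1p_*\C$ with multiplier $\chi$, which vanishes by Lemma \ref{L:deligne}. So $u$ restricts to a holomorphic map $F\to\Pj^1$. This map is a submersion over $\C$, and $u^*\infty=k(Y'\cap F)$ has smooth support. Its fibers are connected because $\C$ is simply connected. This is absurd if $F$ is a curve, and contradicts Theorem \ref{T:fibration} otherwise.
\end{proof}

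\section{Normal bundles which are negative on a divisor}\label{S:negative}

\begin{prop}\label{P:negative}
If $\deg N>0$ and $N\cdot C_0<0$ for some prime divisor $C_0$, then $\F$ is transversely projective.
\end{prop}
\begin{proof}
No positive multiple of $N$ is represented by a semipositive form. So Lemma \ref{L:reider} gives Reider divisors $D_1\ne0$ of $\beta$ and $D_2$ of $s$. Choose connections $h$ and $q$ with poles bounded by them. The class $3N-D_1=\frac52N+\frac12(N-2D_1)$ lies in $\cC\setminus\{0\}$, and it has square zero only if it is proportional to $N$. So $\nabla s$ also has a Reider divisor $D_3$.

We first construct a Zariski decomposition of $N$. Let $\Sigma$ consist of $C_0$ and the components of $D_1,D_2,D_3$. The effective $\R$-divisors $Z$ supported on $\Sigma$ with $N-Z\in\cC$ form a compact set. Choose $Z$ in it maximizing $(N-Z)^2$, and put $P=N-Z$. Comparison with $\varepsilon C_0$ shows that $P^2>0$. So $P$ is interior to $\cC$, and maximality gives $P\cdot C\ge0$ for $C\in\Sigma$, with equality for the components of $Z$. In particular, non-zero effective divisors supported on $Z$ have negative square.

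We claim that
\begin{equation}\label{E:bounds}
D_1\le Z,\qquad D_2\le2Z,\qquad D_3\le3Z-D_1.
\end{equation}
It suffices to prove the following, and to apply it three times in succession. Let $M\equiv kP+Z'$ with $k>0$ and $Z'\ge0$ supported on $Z$, and let $D$ be a Reider divisor of a class in $H^1(X,M^{-1})$, supported on $\Sigma$. Then $D\le Z'$.

Write $D-Z'=D_+-D_-$, with $D_\pm$ effective and without common component. As $(D-M)\cdot D_+\ge0$, we have
\[
D_+^2\ge D_+\cdot(D-Z')\ge kP\cdot D_+\ge0.
\]
As $P\cdot(M-2D)\ge0$, we have $P\cdot D_+=P\cdot D\le\frac k2P^2$. The Hodge index theorem then gives
\[
D_+^2\le(P\cdot D_+)^2/P^2\le\tfrac k2P\cdot D_+.
\]
Hence $P\cdot D_+=D_+^2=0$, and $D_+=0$. This proves \eqref{E:bounds}.

The divisor $\Pi$ of Lemma \ref{L:lift} satisfies $\Pi\le4Z-D_1$. Indeed, $D_1+D_2$ and $D_1+D_3$ are at most $3Z\le4Z-D_1$. The divisor $D_2+(D_2)_\red$ is at most $D_1+D_2$ along the components of $D_1$, and at most $2D_2\le4Z$ along the others. So for $0<\varepsilon\le1$,
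\[
2N-\Pi\equiv A+\Gamma,\qquad A=2(P-Z)+\varepsilon D_1,\qquad\Gamma\ge0.
\]
We have $(P-Z)^2=N\cdot N=0$ and $(P-Z)\cdot P>0$, so $P-Z\in\cC\setminus\{0\}$. Moreover
\[
(P-Z)\cdot D_1=-N\cdot D_1\ge-D_1^2>0.
\]
Thus $\deg A>0$ and $A^2>0$ for small $\varepsilon$. By Lemmas \ref{L:bogomolov} and \ref{L:lift}, $q$ is flat. A pole of $q$ would be both a compact leaf, of square zero, and a component of $Z$, of negative square. So $q$ has no poles.
\end{proof}

\section{Foliations with at most two primitive divisors}\label{S:few}

In this section and the next, $\deg N>0$ and $N\cdot C\ge0$ for every prime divisor $C$.

\subsection{Parallel divisors}
A line bundle or an effective divisor is \emph{parallel} if its class is a positive multiple of $N$. By the Hodge index theorem, an effective divisor $D\ne0$ is parallel if and only if $N\cdot D=0$ and $D^2\ge0$. Every component $C$ of a parallel divisor has $N\cdot C=0$. Hence its connected components are parallel, and $C$ is either contained in or disjoint from any other parallel divisor.

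So two connected parallel divisors $D,D'$ which meet have the same support. They are even proportional: otherwise a multiple of $D-tD'$, for a suitable $t\in\Q$, would be parallel with smaller support. We call a connected parallel divisor \emph{primitive} if its coefficients are coprime. Distinct primitive divisors are disjoint, and every parallel divisor is a sum of primitive ones.

Let $M$ be parallel, and let $D\ne0$ be a Reider divisor of a class in $H^1(X,M^{-1})$. Since $0\le N\cdot(M-2D)=-2N\cdot D\le0$, the class $M-2D$ is a non-negative multiple of $N$. Therefore
\begin{equation}\label{E:parallel}
D\text{ is parallel},\qquad2\deg D\le\deg M,\qquad M(-D)|_D\simeq\cO_D,
\end{equation}
and we have the sequence \eqref{E:destab}.

\begin{prop}\label{P:few}
Suppose that $X$ has $\nu\le2$ primitive divisors, and that no connected finite \'etale covering of $X$ has more than $\nu$. Then $\F$ is transversely projective or virtually closed.
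\end{prop}

\subsection{Proof of Proposition \ref{P:few} when $\nu=0$}
Let $u_1,u_2$ be developments to $\Pj^1$ or $\D$ with $M_{u_k}\equiv e_kN$. We claim that $e_1=e_2$. The non-negative form $\Theta_{u_1}\wedge\Theta_{u_2}\wedge\kappa^{n-2}$ has integral zero, so $du_1\wedge du_2=0$. Let $R_+-R_-\equiv(e_1-e_2)N$ be the divisor of the meromorphic section $du_1/du_2$, with $R_\pm$ effective and without common component. Along each of its components one of the forms $\Theta_{u_k}$ vanishes, so $N\cdot R_\pm=0$. Then $R_\pm^2=R_+\cdot R_-\ge0$. As there are no parallel divisors, $R_\pm=0$, and the claim follows.

By \eqref{E:parallel}, alternative (b) of Lemma \ref{L:reider} does not occur for parallel $M$. So $\beta$ gives a development with $M_u=N$. By the claim and Lemmas \ref{L:reider} and \ref{L:bogomolov},
\[
H^1(X,N^{-2})=H^1(X,N^{-3})=H^0(X,\Omega^1_X\otimes N^{-2})=0.
\]
The first vanishing gives a holomorphic projective connection. The other two and \eqref{E:conormal} give $H^0(X,\Omega^1_\F\otimes N^{-2})=0$, so it is flat. \qed

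\subsection{Restriction to a primitive divisor}

\begin{lemma}\label{L:lefschetz}
Under the hypotheses of Proposition \ref{P:few}, let $D$ be a primitive divisor.
\begin{enumerate}
\item In every linear representation of $\pi_1(X)$, the images of $\pi_1(D)$ and $\pi_1(X)$ have the same Zariski closure.
\item If $M$ is parallel, every class in $H^1(X,M^{-1})$ has a Reider divisor, and $H^0(X,\Omega^1_X\otimes M^{-1})=0$.
\item If $L\equiv0$, then $H^1(X,L)\to H^1(D_\red,L)$ is injective. If moreover $L$ is trivial on $D_\red$, then $L$ is trivial.
\item No meromorphic function has a parallel polar divisor.
\end{enumerate}
\end{lemma}
\begin{proof}
The preimage of $D$ in every connected finite \'etale covering is connected. So $\pi_1(D)$ surjects onto every finite quotient of $\pi_1(X)$. Take a polynomial vanishing on the image of $\pi_1(D)$, and a finitely generated ring over which it and the representation are defined. The residue fields of this ring are finite. So the values of the polynomial on the image of $\pi_1(X)$ lie in every maximal ideal, and they vanish. This proves (1).

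By (1), if a development is locally constant on the preimage of $D$, then its monodromy has a fixed point. A development given by Lemma \ref{L:reider}(a) or Lemma \ref{L:bogomolov} for a parallel bundle is locally constant there, since $\Theta_u\cdot D=0$. But its monodromy has no fixed point. This proves (2).

In (3), $L$ is unitary flat. A class in $H^1(X,L)$ is represented by $\bar\theta$, where $\theta$ is a closed holomorphic $1$-form with values in $L^{-1}$. If the class vanishes on $D_\red$, then by Hodge theory $\theta$ pulls back to zero on a resolution of each component. A primitive of $\theta\neq0$ would be a development to $\C$ which is locally constant over $D$. This is impossible, so $\theta=0$. A trivializing section of $L$ on $D_\red$ is flat by the maximum principle, so the last assertion of (3) follows from (1).

Finally, the level sets of a function as in (4) would give infinitely many primitive divisors.
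\end{proof}

\subsection{Proof of Proposition \ref{P:few} when $\nu\ge1$}
Choose Reider divisors $D_1\ne0$, $D_2$, $D_3$ of $\beta$, $s$, $\nabla s$, where $\nabla$ has poles bounded by $D_1$.

\smallskip\noindent\emph{Step 1. We may take them to be multiples of a single primitive divisor.}
This is clear if $\nu=1$. Suppose that there are two primitive divisors $D$ and $D'$. They are independent in $\Pic(X)\otimes\Q$ by Lemma \ref{L:lefschetz}(4).

Let $M$ be parallel, and let $aD+a'D'$ be a Reider divisor of a class in $H^1(X,M^{-1})$. If $a>0$, then $M(-aD)$ is trivial on $D_\red$. By Lemma \ref{L:lefschetz}(3), $M\sim_\Q aD+bD'$, where $b\in\Q$ is determined by the degree. If also $a'>0$, symmetry and independence give $b=a'$, which contradicts the inequality in \eqref{E:parallel}. So a non-zero Reider divisor is one of the two terms of the unique expression of $M$ in terms of $D$ and $D'$, and its degree is at most that of the other term.

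We may thus assume that $N\sim_\Q D_1+A'$, where $D_1$ is a multiple of $D$, $A'$ is a rational multiple of $D'$, and $\deg D_1\le\deg A'$. Since $3N-D_1\sim_\Q2D_1+3A'$, the divisor $D_3$ is $0$ or $2D_1$. Likewise $D_2$ is $0$ or $2D_1$, unless $D_2=2A'\equiv N$. In that case the class of the extension \eqref{E:destab} for $s$ lies in $H^1(X,L)$ with $L\equiv0$, and it vanishes near $D$. So the extension splits, by Lemma \ref{L:lefschetz}(3). The second summand gives another Reider divisor of $s$. It is disjoint from $D'$, because $E\to\cO_X$ is surjective, and we take it as $D_2$.

\smallskip\noindent\emph{Step 2. Flatness.}
Write $D_k=d_kD$ and $N\equiv\ell D$. By \eqref{E:parallel},
\[
1\le d_1\le\ell/2,\qquad d_2\le\ell,\qquad d_3\le(3\ell-d_1)/2.
\]
Hence $\Pi=\max(d_1+d_2,d_1+d_3)D\le\frac74\ell D$, and $2N-\Pi$ is parallel. By Lemmas \ref{L:lefschetz}(2) and \ref{L:lift}, there is a flat projective connection with poles bounded by $D_2$. If it has no poles, we are done. Otherwise $D$ contains a compact leaf $Y$. This leaf is itself a primitive divisor, so $D=Y$.

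\smallskip\noindent\emph{Step 3. If $D=Y$ is a compact leaf, then $d_1=1$.}
We adapt an argument of Neeman \cite{Nee}. Suppose that $m=d_1\ge2$, and put $G=\cO_X((m-1)Y)$. The bundle $N(-mY)$ is trivial on the scheme $mY$, and $N|_Y\simeq\cO_X(Y)|_Y$. So $G|_Y$ is trivial. Both $G$ and $N(-mY)$ are parallel, so by Lemma \ref{L:lefschetz}(3) they have isomorphic positive powers. Hence $G|_{mY}$ is torsion.

The exponential identifies the kernel of $\Pic(mY)\to\Pic(Y)$ with the complex vector space $H^1(\cO_X(-Y)/\cO_X(-mY))$. This kernel has no torsion, so $G|_{mY}$ is trivial. The obstruction to extending a trivializing section to $X$ lies in
\[
H^1(X,\cO_X(-Y))=\ker\bigl(H^1(X,\cO_X)\to H^1(Y,\cO_Y)\bigr)=0.
\]
We obtain a meromorphic function with polar divisor $(m-1)Y$, contrary to Lemma \ref{L:lefschetz}(4).

Thus $Y$ kills $\beta$, and $\ell\ge2$. By Lemma \ref{L:lefschetz}(1), Proposition \ref{P:log} applies. \qed

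\section{Foliations with a reference fibration}\label{S:reference}

A \emph{reference fibration} is a fibration $f:X\to B$ whose fibers are parallel.

\begin{prop}\label{P:reference}
If there is a reference fibration, then $\F$ is transversely projective or virtually closed.
\end{prop}

\subsection{Cohomology of parallel bundles}
The primitive divisors are now the divisors $f^*b/m_b$. For a $\Q$-divisor $A=\sum a_b\,b$ on $B$ with $m_ba_b\in\Z$, put $L_A=\cO_X(f^*A)$. Then $f_*L_A=\cO_B(\lfloor A\rfloor)$.

\begin{lemma}\label{L:cohomology}
Let $M$ be parallel. If $H^1(X,M^{-1})\ne0$, then $M\simeq L_A$ for some $A$, and there is a meromorphic $1$-form $\xi\ne0$ on $B$ with $f^*\xi\in H^0(X,\Omega^1_X\otimes L_A)$. Whenever $\deg A>0$, the natural map $H^1(B,\cO_B(-\lceil A\rceil))\to H^1(X,L_A^{-1})$ is an isomorphism.
\end{lemma}
\begin{proof}
Give $M$ a metric whose curvature is the pull-back of a positive form on $B$. Let $\gamma$ be a harmonic $(0,1)$-form with values in $M^{-1}$. In the Bochner--Kodaira--Nakano identity for $\gamma$ all terms are non-negative. So $\gamma$ is annihilated by the $(1,0)$-part of the Chern connection, and $\gamma\wedge\overline{df}=0$. Conjugation therefore embeds $H^1(X,M^{-1})$ in
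\[
W=\{\theta\in H^0(X,\Omega^1_X\otimes M):\theta\wedge df=0\}.
\]

If $W\ne0$, then $M$ has a non-zero section on the general fiber. It is numerically trivial there, hence trivial. A meromorphic section of $f_*M$ then gives $M\simeq\cO_X(V)$ with $V$ supported on fibers. After adding fibers, $V$ becomes effective and parallel. So $V=f^*A$ for some $A$.

For $M=L_A$, the elements of $W$ are pull-backs $f^*\xi$ of meromorphic forms on $B$. Let $\xi$ have order $k_b$ at $b$, and let $C$ be a component of $f^*b$ of multiplicity $m_C$. As a section of $\Omega^1_X\otimes L_A$, the form $f^*\xi$ vanishes along $C$ to order
\begin{equation}\label{E:order}
m_C(k_b+1+a_b)-1.
\end{equation}
This is non-negative only if $k_b+\lceil a_b\rceil\ge0$. So $h^1(X,L_A^{-1})\le\dim W\le h^0(B,K_B+\lceil A\rceil)$. The natural map is injective by the Leray spectral sequence, and Serre duality shows that it is bijective.
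\end{proof}

Since $\beta\ne0$, we may write $N=L_A$ and fix $\xi$ as in the lemma. In particular, $\omega$ becomes a meromorphic $1$-form whose zeros and poles lie in fibers. Let $T$ be the zero set of the section $\omega\wedge df$ of $\Omega^2_X\otimes N\otimes f^*T_B$.

\subsection{Proof of Proposition \ref{P:reference} when $f(T)\ne B$}
Let $B^\circ$ be a non-empty Zariski open set which avoids $f(T)$ and the support of $A$. Holomorphic forms on the fibers are closed, so $d\omega\wedge df=0$. Also $d\omega\wedge\omega=0$. Hence $d\omega=g\,dx\wedge\omega$, for a local coordinate $x$ on $B$ and a meromorphic function $g$. Over $B^\circ$ this function is holomorphic, so it is constant on the fibers. Thus $d\omega=f^*\gamma\wedge\omega$ for a meromorphic form $\gamma$ on $B$.

The multivalued form $\eta=\exp(-\int\gamma)\,\omega$ on $f^{-1}(B^\circ)$ is closed. Its classes on the fibers are non-zero and span a rank one local subsystem of $R^1f_*\C$. So $\eta$ has finite monodromy, by Lemma \ref{L:deligne}. To see that $\F$ is virtually closed, it suffices to show that each determination of $\eta$ extends meromorphically across the general point of each component $C$ of the remaining fibers.

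If $C$ is not invariant, this is clear, because $\eta$ is locally a $1$-form in the variable $z_i$ alone. If $C$ is a compact leaf, it is a primitive divisor, so $f^*b=m_bC$ for some $b$. Extracting $t=x^{1/m_b}$, with $x$ centered at $b$, gives an \'etale covering $V$ of a neighborhood of $C$ on which $t$ is a proper submersion onto a disc. The class of $\omega$ on the fiber over $t$ is a meromorphic function of $t$ with values in $H^1(V,\C)$. It equals $\exp(\int\gamma)$ times a constant non-zero vector. So $\exp(\int\gamma)$ is meromorphic in $t$, and $\eta$ is meromorphic on $V$. \qed

\subsection{Proof of Proposition \ref{P:reference} when $f(T)=B$}\

\smallskip\noindent\emph{Step 1. The normal bundle.}
Let $T_0$ be an irreducible component of $T$ which dominates $B$. Along $T_0$, the sections $f^*\xi$ and $\omega$ of $\Omega^1_X\otimes N$ are proportional, and $\omega$ has no zeros. Their ratio is a holomorphic function on $T_0$, hence a constant. It is non-zero, because $f^*\xi$ has no zeros on a general fiber. So every fiber has a component $C$ for which \eqref{E:order} vanishes. Since $m_b$ divides $m_C$ and $m_ba_b\in\Z$, this forces $k_b+1+a_b=1/m_b$. Writing $K$ for the divisor of $\xi$, we get
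\begin{equation}\label{E:anticanonical}
A=-(K+\Delta).
\end{equation}

In particular $\deg(K+\Delta)<0$, so the orbifold fundamental group of $(B,\Delta)$ is finite. This group is the quotient of $\pi_1(X)$ by the image of $\pi_1(F)$, where $F$ is a general fiber \cite[Section 4.1]{Dlz}. We replace $X$ by the corresponding finite \'etale covering and $f$ by its Stein factorization, to which the above applies again. Now $\pi_1(F)\to\pi_1(X)$ is surjective. So $B=\Pj^1$, and we may assume that $\Delta$ is supported on $\{0,\infty\}$, with $m_0\ge m_\infty$ coprime. Let $D$ and $D'$ be the primitive divisors over $0$ and $\infty$. By \eqref{E:anticanonical}, $N\simeq\cO_X(D+D')$.

\smallskip\noindent\emph{Step 2. Let $L=L_G$. If $\deg G\ge0$, the coboundary map
\[
\delta:H^0(X,\Omega^1_\F\otimes L^{-1})\to H^1(X,N^{-1}\otimes L^{-1})
\]
of \eqref{E:conormal} is zero. If $\deg G>0$, then $H^0(X,\Omega^1_\F\otimes L^{-1})=0$.}

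We have $\lceil G-\Delta\rceil=\lfloor G\rfloor$. So Lemma \ref{L:cohomology} and \eqref{E:anticanonical} identify the target of $\delta$ with $H^1(B,K-\lfloor G\rfloor)$. For $G=0$ this is a line, spanned by $\beta$. As $\beta$ has non-zero image in $H^1(X,\Omega^1_X)$, we get $\delta=0$ in this case. In general, it follows that $\sigma\delta(c)=\delta(\sigma c)=0$ in $H^1(B,K)$ for all $c$ and all $\sigma\in H^0(B,\lfloor G\rfloor)$. So $\delta(c)=0$ by Serre duality.

If $\deg G>0$, a non-zero section of $\Omega^1_X\otimes L^{-1}$ would give a development $u$ to $\D$, by Lemma \ref{L:bogomolov}. Since $\Theta_u\cdot F=0$, it would be locally constant over $F$. As $\pi_1(F)$ surjects onto $\pi_1(X)$, its monodromy would have a fixed point, which is impossible. Together with $\delta=0$, this proves the second assertion.

\smallskip\noindent\emph{Step 3. Conclusion.}
By Lemma \ref{L:cohomology}, $H^1(X,N^{-1}(D))=H^1(\Pj^1,\cO(-1))=0$. So there is an affine connection $h$ with poles bounded by $D$. Then $d_\F h$ is a section of $\Omega^1_\F\otimes L^{-1}$, where $L=N(-2D)\simeq\cO_X(D'-D)$.

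Suppose that $m_0>m_\infty$. Then $h$ is flat, by Step 2. It has a pole because $\beta\ne0$. So $D$ contains a compact leaf $Y$, and $D=Y$. Moreover $N\equiv(1+m_0/m_\infty)Y$. The map $\pi_1(Y)\to\pi_1(X)$ is surjective, because a tubular neighborhood of $Y$ contains a general fiber. We conclude by Proposition \ref{P:log}.

Suppose that $m_0=m_\infty=1$. Then $D$ may be any fiber. By \eqref{E:riccati}, $\delta(d_\F h)$ is the image of $s$ in $H^1(X,N^{-2}(2D))$, and it vanishes by Step 2. Thus $s\in H^1(X,N^{-2})=H^1(\Pj^1,\cO(-4))$ is annihilated by the square of every linear form. These squares span $H^0(\Pj^1,\cO(2))$, so $s=0$ by Serre duality. Hence there is a holomorphic projective connection. It is flat by Step 2, applied with $G=2A$. \qed

\section{Synthesis}\label{S:synthesis}

\begin{thm}\label{T:main}
Let $\F$ be a smooth codimension one holomorphic foliation on a compact K\"ahler manifold $X$. Then $\F$ is transversely projective or virtually closed. More precisely, $\F$ is not transversely projective if and only if
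\begin{enumerate}
\item $\F$ is not a fibration; and
\item on a finite \'etale covering of $X$, it is defined by a closed meromorphic $1$-form which is neither of type (A) nor of type (M).
\end{enumerate}
\end{thm}
\begin{proof}
By Proposition \ref{P:nonpositive}, we may assume that $\deg N>0$, and we may replace $X$ by any connected finite \'etale covering. If $N$ is negative on a prime divisor of some covering, we apply Proposition \ref{P:negative}. Otherwise, suppose that some covering has three primitive divisors. Theorem \ref{T:three} gives a fibration whose fibers are orthogonal to $N$, hence parallel, and we apply Proposition \ref{P:reference}. In the remaining case we apply Proposition \ref{P:few} to a covering with the largest number of primitive divisors. This proves the first assertion. The second follows from it, Theorem \ref{T:fibration}, and Propositions \ref{P:nonpositive} and \ref{P:criterion}.
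\end{proof}

\begin{cor}\label{C:simply}
If $X$ is simply connected, for instance if it is a rationally connected projective manifold, then the leaves of $\F$ are the fibers of a holomorphic submersion $X\to\Pj^1$.
\end{cor}
\begin{proof}
If $\F$ is transversely projective, analytic continuation of a chart of the structure gives a submersion $X\to\Pj^1$. Its fibers are connected because $\Pj^1$ is simply connected.

Otherwise $\F$ is not a fibration, and it is defined by a closed meromorphic form $\eta$. Let $\lambda_j$ be the residues of $\eta$ along its polar leaves $Y_j$. They are not all zero, since $\eta$ is not exact. As $\sum\lambda_jY_j\equiv0$, there are at least two polar leaves. Their classes are proportional, so suitable multiples are linearly equivalent. This gives a fibration $f:X\to\Pj^1$ with fibers $f^*b_j=m_jY_j$, and $\sum\lambda_j/m_j=0$. Let $\gamma$ be the logarithmic form on $\Pj^1$ with residues $\lambda_j/m_j$ at the points $b_j$. Then $\eta-f^*\gamma$ has no residues, so it equals $dg$ for a meromorphic function $g$. This function is holomorphic, hence constant, on the general fiber. So $\eta\wedge df=0$, a contradiction.
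\end{proof}

The exceptions in Theorem \ref{T:main} occur in every dimension $n\ge2$, as one sees by taking products with the turbulent examples of \cite{BD,FMP}. We end by showing that the K\"ahler hypothesis is needed even for the first assertion.

\begin{example}
Let $H$ be the quotient of $\C^2\setminus\{0\}$ by $(x,y)\mapsto(x/4,y/2)$. As in \cite[Example 3.3]{FMP}, $u=x/y^2$ is a quasi-smooth fibration on $H$ with bad orbifold base. The group $\Aff(\C)$ acts on $H$ by $(x,y)\mapsto(ax+by^2,y)$, sending $u$ to $au+b$. Take a curve of genus two and a representation of its fundamental group onto the group generated by $u\mapsto2u$ and $u\mapsto u+1$. The associated flat $H$-bundle is a compact threefold, on which the level sets of $u$ define a smooth foliation.

This foliation is not transversely projective, because its restriction to $H$ is not. It is not virtually closed either. Indeed, a closed form defining it would lift to $R(u)du$, with $R$ rational. This form would be invariant under $u\mapsto u+m$ and $u\mapsto2^mu$ for some $m\ge1$, which forces $R=0$.
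\end{example}

\end{document}
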